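\documentclass[final,1p,sort&compress]{elsarticle}
\usepackage{amsmath,amssymb}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\ve}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\te}{\theta}
\newcommand{\vt}{\vartheta}
\newcommand{\vp}{\varphi}
\newcommand{\vr}{\varrho}
\newcommand{\ze}{\zeta}
\newcommand{\om}{\omega}
\newcommand{\bev}{\mathbf{e}}
\newcommand{\bq}{\mathbf{q}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bnu}{{\boldsymbol{\nu}}}
\newcommand{\bt}{{\boldsymbol{\vt}}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\EE}{{\mathbb E}}
\newcommand{\MM}{{\mathbb M}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
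\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\fA}{{\mathfrak A}}
\newcommand{\ft}{{\mathfrak t}}
\newcommand{\fsl}{\mathrm{sl}(m)}
\newcommand{\sM}{{\mathsf M}}
\newcommand{\sK}{{\mathsf K}}
\newcommand{\HA}{\cH^{(\mathrm A)}}
\newcommand{\HD}{\cH^{(\mathrm D)}}
\newcommand{\pa}{\partial}
\newcommand\ket[1]{|#1\rangle}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\PV}{\mathrm{PV}\!\!}
\newcommand{\iu}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\dd}{\mathrm{d}}
\newdefinition{remark}{Remark}

\begin{document}
\begin{frontmatter}
\title{Current algebra and entanglement entropy\\ of the Haldane--Shastry spin chains of $A_{N-1}$ and $D_N$ type}
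\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove two basic predictions of conformal field theory for the antiferromagnetic $\mathrm{su}(m)$ Haldane--Shastry chain, for every $m\ge2$. We first show that its spin density, together with the time evolution, converges to that of the level-one $\mathrm{su}(m)$ Wess--Zumino--Witten model. We then show that the ground state entanglement entropy of $L$ consecutive spins is $\frac{m-1}3\log L+O\big((\log\log L)^3\big)$, uniformly in the number of sites $N\ge2L$ (a multiple of $m$). This is the Calabrese--Cardy law with central charge $m-1$. For the open chain of $D_N$ type with even $m$ we determine the ground states, and prove the corresponding law with coefficient $\frac{m-1}6$. In both cases we also derive a central limit theorem for the entanglement spectrum. The proofs rest on a moment bound for the lattice currents which is independent of the number and position of the sites, and on a loop equation obtained from the level-one null vector.
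\end{abstract}
\end{frontmatter}

\section{Introduction}\label{sec.intro}

Spin chains with inverse-square exchange are among the few strongly interacting quantum systems whose spectrum is known in closed form. The first of them was found by Haldane and Shastry~\cite{Ha88,Sh88}, and was soon extended to $\mathrm{su}(m)$ spins~\cite{Ka92,HH92}. The Haldane--Shastry (HS) chain has an exact Yangian symmetry at finite size~\cite{HHTBP92,BGHP93}, and it arises from the spin Sutherland model in the strong coupling limit by Polychronakos's freezing trick~\cite{Po93}. The latter construction also yields open chains associated with other root systems~\cite{BPS95,EFGR05}. In particular, Basu-Mallick, Finkel and Gonz\'alez-L\'opez~\cite{BFG11} solved the spin Sutherland model of $D_N$ type and computed the partition function of its chain, which is not a limit of the $BC_N$ one.

Much of the interest in these chains comes from the belief that they are lattice versions of the $\mathrm{su}(m)$ Wess--Zumino--Witten (WZW) model at level one, a conformal field theory with central charge $c=m-1$. As far as the spectrum is concerned this is well understood~\cite{HHTBP92,BPS94,BLS94,Ug96}; see Ref.~\cite{FG22} for the critical behavior of open chains. Less is known about the states. The dynamical two-point function of the HS chain was found in Refs.~\cite{HZ93,YSAK00}, and for $m=2$ the diagonal correlations are Pfaffians~\cite{SP17}. The ground state is a conformal block of the WZW model, and therefore satisfies null vector equations~\cite{CS10,NCS11,TNS14,BQ14}. Similar descriptions exist for excited states~\cite{HSTN15} and for the $\mathrm{su}(m)$-invariant open chains~\cite{TS15,BFG16}. They provide the amplitudes of the states, but not their scalar products or reduced density matrices.

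The best known prediction of conformal field theory about the ground state of a critical chain concerns its entanglement~\cite{HLW94,VLRK03,CC04}. The von Neumann entropy of a block of $L$ spins should grow as $\frac c3\log L$ in a periodic chain, and as $\frac c6\log L$ if the block lies at the end of an open one. This Calabrese--Cardy law has become the standard numerical tool for measuring $c$. It has been proved for models equivalent to free particles~\cite{JK04,KM04,LSS14}. Logarithmic laws of a different, non-conformal origin are known for some frustration-free chains~\cite{PS05,BCMNS12}. For interacting conformal spin chains, on the other hand, we know of no published proof. The evidence consists of exact computations for short blocks~\cite{NCC09} and of numerical data, which for chains of HS type can be found in Refs.~\cite{CS10,TNS14,TS15}. (The entropy studied in Ref.~\cite{KH07} for the Sutherland model refers to a partition of the particles, and not of space.)

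Our main result is a proof of the Calabrese--Cardy law for the $\mathrm{su}(m)$ HS chain, with $c=m-1$, and of its boundary version for the $D_N$ chain of Ref.~\cite{BFG11}. We also determine to second order the Schmidt rank needed to approximate the ground state with a given accuracy. For the periodic chain we show, in addition, that the spin density and its time evolution converge to those of the WZW model.

Let us indicate where the method comes from. We use two known properties of level-one conformal blocks: the null vector equation~\cite{NCS11,TNS14}, and the vanishing of the square of a root current~\cite{LP85}. We turn the second one into a uniform bound on the spin fluctuations. We turn the first one into an approximate Gaussian integration by parts formula, which plays the role of the loop equation of random matrix theory~\cite{Jo98,LLW19}. The usual derivation of that equation, by an infinitesimal displacement of the particles, is not available on a lattice. Gaussian fluctuations do not by themselves determine an entropy, since they say nothing about the remaining degrees of freedom. We control these through the Jastrow form of the ground state. What is left is the entropy of a free field in logarithmic coordinates, which we evaluate along the lines of Refs.~\cite{BKLS86,CW94}.

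The plan of the paper is the following. In Section~\ref{sec.models} we define the chains, describe their ground states and state our results. Section~\ref{sec.null} contains the null vector equations and the fluctuation bounds. In Section~\ref{sec.ca} we derive from them the current algebra, and in Section~\ref{sec.loop} the loop equation. The entanglement entropy is computed in Section~\ref{sec.ent}. Section~\ref{sec.remarks} discusses some questions that remain open.

\section{The models}\label{sec.models}

We fix $m\ge2$, and take the number of sites to be $N=mN_0$. A vector in $\Sigma=(\CC^m)^{\otimes N}$ will be regarded as a function of the configuration $\bs\in\{1,\dots,m\}^N$, and $s_i$ will be called the color of site $i$. If $X$ is an $m\times m$ matrix, $X_i$ denotes its action on site $i$. We write
\[
E^{\al\be}=\ket\al\langle\be|\,,\qquad n^\al=E^{\al\al}\,,\qquad q^\al=n^\al-\tfrac1m\,,\qquad \bq_i=(q_i^1,\dots,q_i^m)\,.
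\]
The value of $\bq_i$ when $s_i=\al$ will be denoted by $\bev_\al$. These vectors span a hyperplane $\ft\subset\RR^m$, and satisfy $\bev_\al\cdot\bev_\be=\de_{\al\be}-1/m$.

The antiferromagnetic HS chains of $A_{N-1}$ and $D_N$ type have Hamiltonians
\begin{align}
\HA&=\frac12\sum_{i<j}\sin^{-2}\Big(\frac{\pi(i-j)}N\Big)\,(1+S_{ij})\,,\label{HA}\\
\HD&=\frac12\sum_{i<j}\Big[\sin^{-2}(\vt_i-\vt_j)\,(1+S_{ij})+\sin^{-2}(\vt_i+\vt_j)\,(1+S_iS_jS_{ij})\Big],\label{HD}
\end{align}
where $S_{ij}$ exchanges two spins and $S$ is the spin reversal matrix. In the $D_N$ case we assume that $m$ is even. The eigenvalues $\pm1$ of $S$ then have multiplicity $m/2$, and we take the basis vectors $\ket\al$ to be eigenvectors of $S$.

The sites $0=\vt_1<\dots<\vt_N=\pi/2$ of the chain~\eqref{HD} were found in Ref.~\cite[Section~2]{BFG11}. If $\xi_i=\cos2\vt_i$, then $\xi_2,\dots,\xi_{N-1}$ are the zeros of the Jacobi polynomial $P_{N-2}^{(1,1)}$, and
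\begin{equation}\label{equil}
\sum_{i;\,i\ne j}\frac1{\xi_i-\xi_j}=0\,,\qquad 1<j<N\,.
\end{equation}
The function $y=\sin^{3/2}\te\,P^{(1,1)}_{N-2}(\cos\te)$ vanishes at the $N$ points $2\vt_i$, and satisfies~\cite[Section~4.7]{Sz75}
\[
y''+\big[(N-\tfrac12)^2-\tfrac34\sin^{-2}\te\big]y=0\,.
\]
By Sturm's comparison theorem its zeros are at least $\pi/(N-\frac12)$ apart. Since the $N-1$ gaps add up to $\pi$, we obtain
\begin{equation}\label{gaps}
\vt_{i+1}-\vt_i\ge\frac\pi{2N-1}\,,\qquad \vt_i=\frac{\pi i}{2N}+O(N^{-1})\,.
\end{equation}

The ground states of both chains are of the form
\begin{equation}\label{det}
\psi(\bs)\propto\det\big(\de_{s_i\al}\,\phi_\al(x_i)\,x_i^k\big)\,,
\end{equation}
where the rows are labeled by $i$ and the columns by the pairs $(\al,k)$ with $0\le k<N_0$. Thus $\psi(\bs)$ vanishes unless $\sum_i\bq_i=0$, in which case
\begin{equation}\label{jastrow}
\psi(\bs)\propto(-1)^{\#\{i<j\,:\,s_i>s_j\}}\prod_i\phi_{s_i}(x_i)\prod_{i<j}(x_j-x_i)^{\de_{s_is_j}}\,.
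\end{equation}
We always normalize $\psi$ to unity. When $\phi_\al\equiv1$ this state is an $\mathrm{su}(m)$ singlet, and it changes only by a constant factor under a M\"obius transformation of the nodes $x_i$. The singlet with nodes $z_j=\e^{2\pi\iu j/N}$ is the unique ground state of $\HA$~\cite{Ha88,Sh88,Ka92,HH92,HHTBP92,TNS14}.

We shall now show that the ground space of $\HD$ is spanned by the two states $\psi_\ep$, $\ep=\pm$, given by Eq.~\eqref{det} with
\begin{equation}\label{psiD}
x_i=\xi_i\,,\qquad \phi_\al(\xi)=\sqrt{1\pm\xi}\quad\text{if}\quad S\ket\al=\pm\ep\ket\al\,.
\end{equation}
Let $\cH(\bx)$ be the matrix~\eqref{HD} with $\bt$ replaced by $\bx$. The spin Sutherland Hamiltonian of $D_N$ type is $H=H_{\mathrm{sc}}+4a\cH(\bx)$. Its scalar part has the ground state $\rho=\prod_{i<j}|\sin(x_i-x_j)\sin(x_i+x_j)|^a$, with some energy $E_0$, and $\bt$ is the only maximum of $\rho$ in the Weyl alcove. By Ref.~\cite[Section~3.4]{BFG11}, the eigenvalues of $H$ are
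\[
E_0+4a\,\cE(\bnu)+|\bnu|^2\,,\qquad \cE(\bnu)=\sum_k\nu_k(N-k)\,,
\]
where $\nu_1\ge\dots\ge\nu_N\ge0$ are integers of equal parity. For each chirality $\ep=\pm$, a positive value repeated $k$ times contributes a factor $\binom mk$ to the degeneracy, and the value $0$ a factor $\binom{m/2}k$.

For odd $\nu_k$ the minimum $\cE_0$ of $\cE$ is attained only at $\nu_{N-k}=2\lfloor k/m\rfloor+1$. For even $\nu_k$ we have $\nu_{N-k}\ge2\lfloor k/m+\frac12\rfloor$, whence $\cE\ge\cE_0+N_0m^2/4$. Thus exactly two eigenfunctions have $\cE<\cE_0+1$. Each is the first element of the triangular basis of its sector, namely $\rho\,\Phi_\ep$. Here $\Phi_\ep$ is the Slater determinant of the orbitals $\cos((2k+1)x)\ket\al$ with $S\ket\al=\ep\ket\al$ and $\sin((2k+1)x)\ket\al$ with $S\ket\al=-\ep\ket\al$, for $0\le k<N_0$. Clearly $\Phi_\ep(\bt)$ is a nonzero multiple of $\psi_\ep$. Since $-\nabla^2\Phi_\ep=|\bnu|^2\Phi_\ep$ and $\nabla\rho(\bt)=0$, the eigenvalue equation at the point $\bt$ reads $\HD\psi_\ep=\cE_0\psi_\ep$.

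On the other hand, the average of $\cH(\bx)$ with weight $\rho^2$ tends to $\HD$ as $a\to\infty$. The min-max principle with trial space $\rho\,\Sigma$ then shows that the first eigenvalue of $\HD$ is at least $\cE_0$, and the third one at least $\cE_0+1$. This proves our claim.\medskip

In order to state our results, we introduce the Fourier modes of the spin density
\[
\si_X(k)=\sum_jz_j^kX_j\,,\qquad X\in\fsl\,,\quad k\in\ZZ\,.
\]
Let $\fA$ be the algebra of noncommutative polynomials in the symbols $\si_X(k)$, with coefficients independent of $N$. The vacuum sector of the WZW model is generated from a unit vector $\Omega$ by two commuting copies $J$, $\bar J$ of the level-one current algebra
\[
[J^X_k,J^Y_l]=J^{[X,Y]}_{k+l}+k\tr(XY)\,\de_{k+l,0}\,,\qquad (J_k^X)^\dagger=J_{-k}^{X^\dagger}\,,\qquad J_k^X\Omega=0\quad(k\ge0)\,.
\]
Its Hamiltonian is $L_0+\bar L_0$. We let $\fA$ act on this space by $\si_X(k)=J^X_k+\bar J^X_{-k}$.

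Next, let $\la_1\ge\la_2\ge\cdots$ be the eigenvalues of the reduced density matrix of the spins $1,\dots,L$ in a ground state, and set
\[
\cS=-\sum_j\la_j\log\la_j\,,\qquad \tau(t)=\sum_{j>\e^t}\la_j\,.
\]
Thus $\tau(t)$ is the weight lost by truncating the state to Schmidt rank $\e^t$. We define
\[
\cS_0=\begin{cases}\frac{m-1}3\log L&\text{for $\HA$, with } L\le N/2\,,\\[3pt]
\frac{m-1}6\log L&\text{for $\HD$, with } c_0N\le L\le(1-c_0)N\,,\end{cases}
\]
where $c_0>0$ is fixed. We shall prove the following three statements.
\begin{enumerate}[I)]
\item \emph{Let $\psi$ be the ground state of $\HA$, and $\cE_0$ its energy. For all $P,P'\in\fA$ and $t\in\RR$,}
\begin{equation}\label{main1}
\big\langle P\psi,\e^{-\iu t(\HA-\cE_0)/N}P'\psi\big\rangle
=\big\langle P\Omega,\e^{-\iu t(L_0+\bar L_0)}P'\Omega\big\rangle+O\Big(\frac{1+|t|}{\sqrt N}\Big)\,.
\end{equation}
\item \emph{For every ground state of $\HA$ or $\HD$, as $L\to\infty$ we have, uniformly in $N$,}
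\begin{equation}\label{main2}
\cS=\cS_0+O\big((\log\log L)^3\big)\,.
\end{equation}
\item \emph{In the same limit, for every $y\in\RR$,}
\begin{equation}\label{main3}
\tau\big(\cS_0+y\sqrt{\cS_0}\,\big)\longrightarrow\frac1{\sqrt{2\pi}}\int_y^\infty\e^{-x^2/2}\,\dd x\,.
\end{equation}
\end{enumerate}

\begin{remark}
Since $\xi_1=-\xi_N=1$, we have $S_1\psi_\ep=-S_N\psi_\ep=\ep\psi_\ep$. Moreover, $\psi_+$ and $\psi_-$ differ by a relabeling of the colors. Hence the Schmidt weights of $c_+\psi_++c_-\psi_-$ are the numbers $|c_\pm|^2\la_j$, where the $\la_j$ refer to $\psi_+$. It is therefore enough to prove II) and III) for $\psi_+$, which from now on we call $\psi$.
\end{remark}

In what follows $C$ denotes a positive constant depending only on $m$ and $c_0$, whose value may change from line to line.

\section{Null vectors and fluctuation bounds}\label{sec.null}

\subsection{The exchange identity}

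We need a version of the null vector equation of Refs.~\cite{NCS11,TNS14} which allows for the weights $\phi_\al$. We shall only use that $\phi_\al^2$ is an affine function. For $\al\ne\be$ we define
\[
(\ka_{\al\be},b_{\al\be})=\begin{cases}(1,0)\,,&\phi_\al=\phi_\be\,,\\
(\phi_\al\phi_\be,\,2\phi_\al'/\phi_\al)\,,&\text{otherwise,}\end{cases}
\]
and we abbreviate $\ka_i=\ka_{\al\be}(x_i)$. We claim that, for every site $i$ other than the two ends of the $D_N$ chain,
\begin{equation}\label{exch}
\sum_{j;\,j\ne i}\frac{\ka_j}{\ka_i}\,\frac{E_i^{\al\be}E_j^{\be\al}}{x_i-x_j}\,\psi
=n_i^\al\bigg(\sum_{j;\,j\ne i}\frac{n_j^\al-n_j^\be}{x_i-x_j}+b_{\al\be}(x_i)\bigg)\psi\,.
\end{equation}
By continuity we may assume that no weight vanishes. Both sides are then zero at $\bs$ unless $\psi(\bs)\ne0$ and $s_i=\al$. For such a configuration let
\[
R(x)=\prod_{k\ne i,\,s_k=\al}(x-x_k)\Big/\prod_{s_j=\be}(x-x_j)=\sum_{s_j=\be}\frac{R_j}{x-x_j}\,.
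\]
Suppose first that $\phi_\al=\phi_\be$. By Eq.~\eqref{det}, exchanging the colors of $i$ and of a site $j$ with $s_j=\be$ multiplies $\psi(\bs)$ by
\[
p_j=-\frac{R_j}{(x_i-x_j)R(x_i)}\,,\qquad\text{and}\qquad
\sum_jp_j=-1\,,\quad\sum_j\frac{p_j}{x_i-x_j}=\frac{R'(x_i)}{R(x_i)}\,.
\]
The last equality is Eq.~\eqref{exch}. If $\phi_\al\ne\phi_\be$, the weights and the quotient $\ka_j/\ka_i$ multiply $p_j$ by $\phi_\al^2(x_j)/\phi_\al^2(x_i)=1-b_{\al\be}(x_i)(x_i-x_j)$, which produces the last term.

Let $v$ be a function (vanishing at the ends of the $D_N$ chain), and set $v_i=v(x_i)$. We subtract from Eq.~\eqref{exch} the same equation with $\al$ and $\be$ interchanged, multiply by $v_i$, and sum over $i$ and $\be$. Since
\[
\sum_\be(n_i^\al+n_i^\be)(n_j^\al-n_j^\be)=2q_j^\al+mq_i^\al q_j^\al-\bq_i\cdot\bq_j\,,
\]
the result is
\begin{equation}\label{smeared}
\sum_{\be;\,\be\ne\al}\sum_{i\ne j}\frac{v_i\ka_i^{-2}+v_j\ka_j^{-2}}{x_i-x_j}\,\ka_i\ka_jE_i^{\al\be}E_j^{\be\al}\psi=(U_1+U_2+U_3)\psi\,,
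\end{equation}
where
\begin{gather*}
U_1=2\sum_{i\ne j}\frac{v_i\,q_j^\al}{x_i-x_j}\,,\qquad
U_2=\frac12\sum_{i\ne j}\frac{v_i-v_j}{x_i-x_j}\big(mq_i^\al q_j^\al-\bq_i\cdot\bq_j\big)\,,\\
U_3=\sum_{\be;\,\be\ne\al}\sum_iv_i\big(b_{\al\be}(x_i)n_i^\al-b_{\be\al}(x_i)n_i^\be\big)\,.
\end{gather*}

\subsection{Moment bounds for the currents}

In the $A_{N-1}$ case, let $r_1,\dots,r_N\in\RR$ be the images of the nodes $z_i$ under any M\"obius map from the circle to the line. In the $D_N$ case, let $r_i=\tan\vt_i$. For $X\in\fsl$ we define, respectively,
\[
\cJ_X(\ze)=\sum_i\frac{X_i}{\ze-r_i}\,,\qquad\qquad
\cJ_X(\ze)=\sum_i\Big(\frac{X_i}{\ze-r_i}+\frac{\bar X_i}{\ze+r_i}\Big)\,,\quad\bar X\equiv SXS\,,
\]
the term with $r_N=\infty$ being zero. Let $\cC$ be the closed absolutely convex hull of the operators $|\im\ze|\,\cJ_X(\ze)$ with $\ze\notin\RR$ and $\|X\|\le1$. The elements of $\cC$ can have norm of order $N$. Nevertheless, we shall prove that
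\begin{equation}\label{moments}
V_k\equiv\sup\big\{\|B_1\cdots B_l\psi\|:0\le l\le k,\ B_1,\dots,B_l\in\cC\big\}\le C_k\,,
\end{equation}
where $C_k$ depends only on $k$ and $m$. The proof is based on the following two facts:
\begin{enumerate}[i)]
\item $\cC^\dagger=\cC$ and $[\cC,\cC]\subset C\,\cC$.
\item If $X$ is nilpotent of rank one, $\|X\|\le1$ and $B=|\im\ze|\,\cJ_X(\ze)$, then $B^2\psi\in C\,\cC\psi$.
\end{enumerate}

The first part of i) is clear. As to the second one, in the $A_{N-1}$ case we have
\[
[\cJ_X(\ze),\cJ_Y(\ze')]=\frac{\cJ_{[X,Y]}(\ze')-\cJ_{[X,Y]}(\ze)}{\ze-\ze'}\,.
\]
In the $D_N$ case one must subtract the same expression with $(Y,\ze')$ replaced by $(\bar Y,-\ze')$. Let $\eta=|\im\ze|\le\eta'=|\im\ze'|$. If $|\ze-\ze'|\ge\eta'/2$, the quotient multiplied by $\eta\eta'$ obviously belongs to $C\,\cC$. Otherwise this follows from Cauchy's formula on the circle of radius $3\eta'/4$ about $\ze'$.

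To prove ii), we first show that the singlet $\psi_0$ with arbitrary nodes $x_i$ satisfies
\begin{equation}\label{nil}
\bigg(\sum_i\frac{X_i}{\ze-x_i}\bigg)^2\psi_0=0\,.
\end{equation}
By $\mathrm{su}(m)$ invariance we can take $X=E^{\be\al}$ with $\be\ne\al$. The operator $\exp\big(t\sum_iX_i/(\ze-x_i)\big)$ adds $t\,x^k(\ze-x)^{-1}\ket\be$ to each column $x^k\ket\al$ of the determinant~\eqref{det}. Modulo the columns of color $\be$, this equals $t\ze^k$ times the fixed column $(\ze-x)^{-1}\ket\be$. The determinant is thus affine in $t$, which proves~\eqref{nil} and settles the $A_{N-1}$ case.

In the $D_N$ case we may assume by continuity that $0<r_i<\infty$. Then $\psi\propto G\psi_0$, where $\psi_0$ is the singlet with nodes $r_i^2=(1-\xi_i)/(1+\xi_i)$, and
\[
G=\bigotimes_ig(r_i)\,,\qquad g(r)=\tfrac12(1+S)+\tfrac r2(1-S)\,.
\]
Write $g(r)Xg(r)^{-1}=X^0+rX^++r^{-1}X^-$, so that
\[
\cJ_X(\ze)=2\sum_i\frac{\ze X_i^0+r_i(X_i^++X_i^-)}{\ze^2-r_i^2}\,.
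\]
If $Y=Y^-$, the operator $W_Y=2\sum_iY_i/r_i=2G\big(\sum_iY_i\big)G^{-1}$ annihilates $\psi$. Applying Eq.~\eqref{nil} at the point $\ze^2$ to the matrix $g(\ze)^{-1}Xg(\ze)$ we obtain $(\cJ_X(\ze)+W_{X^-})^2\psi=0$. Hence
\[
\cJ_X(\ze)^2\psi=[\cJ_X(\ze),W_{X^-}]\psi
=\frac2\ze\big(\cJ_{[X,X^-]}(\ze)+W_{[X^0,X^-]}\big)\psi=\frac2\ze\,\cJ_{[X,X^-]}(\ze)\psi\,,
\]
and ii) follows since $|\im\ze|\le|\ze|$.

We can now prove Eq.~\eqref{moments}. Each $V_k$ is finite, and $V_0=1$. Let $B$ be as in ii), let $B'=[B,B^\dagger]$, and set $\vp=B_2\cdots B_k\psi$. Moving both factors $B$ to the right and using i) and ii), we find $\|B^2\vp\|\le C_kV_k$. Therefore
\begin{align*}
\|B^\dagger B\vp\|^2&=\|B^2\vp\|^2+\langle B^\dagger B\vp,B'\vp\rangle+\langle B\vp,[B',B]\vp\rangle\\
&\le C_kV_k\big(V_k+\|B^\dagger B\vp\|\big)\,.
\end{align*}
It follows that $\|B^\dagger B\vp\|\le C_kV_k$, and thus $\|B\vp\|^2\le\|\vp\|\,\|B^\dagger B\vp\|\le C_kV_{k-1}V_k$. Since the nilpotent matrices of rank one span $\fsl$, we conclude that $V_k^2\le C_kV_{k-1}V_k$. This establishes~\eqref{moments} by induction.\medskip

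We shall also need a bound for sums with a sharp cutoff. If $\Lambda$ is a set of consecutive sites and $\|X\|\le1$, then
\begin{equation}\label{sharp}
\Big\|\sum_{i\in\Lambda}X_i\psi\Big\|\le\begin{cases}C\log\big(2+\min(|\Lambda|,N-|\Lambda|)\big)&(A_{N-1})\,,\\ C\log N&(D_N)\,.\end{cases}
\end{equation}
Indeed, the function $f(\ze)=\cJ_X(\ze)\psi$ satisfies $\|f(\ze)\|\le C/|\im\ze|$. We claim that $\|f(\ze)\|\le C/d$, where $d$ is the distance from $\ze$ to the poles. This is clear if $|\im\ze|\ge d/4$. Otherwise, we apply the maximum principle to $\big((\ze'-x)^2-d^2/4\big)f(\ze')$ in the disk of radius $d/2$ about $x=\operatorname{Re}\ze$. The prefactor has modulus $d\,|\im\ze'|$ on the boundary and at least $d^2/4$ at $\ze'=\ze$, which gives the claim.

Integrate now $f$ over a circle with diameter $[r',r'']$, whose endpoints are at a distance at least $1/(CN)$ from the poles. The sum of the enclosed residues is then bounded by $C\log(2+N(r''-r'))$. In the $D_N$ case Eq.~\eqref{gaps} allows us to enclose any set of consecutive interior sites with $r''-r'\le CN$, and the two ends contribute $O(1)$. In the $A_{N-1}$ case we may assume that $|\Lambda|\le N/2$, since $\psi$ is a singlet. Taking $r=\tan(\te/2)$, with the angle $\te$ measured from a generic point near the middle of $\Lambda$, we have $r''-r'\le C|\Lambda|/N$. This proves~\eqref{sharp}.

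\section{The current algebra}\label{sec.ca}

In this section we prove statement I). Let $c_{ij}=(z_i+z_j)/(z_i-z_j)$, and define the lattice spin current by
\[
I_X(k)=\frac1{2N}\sum_{i\ne j}z_i^kc_{ij}(X_i-X_j)S_{ij}\,.
\]
Note that $I_X(k)^\dagger=I_{X^\dagger}(-k)$, and similarly for $\si_X(k)$. Taking a Cayley transform for the map $z_i\mapsto r_i$, we can write $\si_X(k)$ as a fixed linear combination of $\lim_{\ze\to\iu\infty}\ze\cJ_X(\ze)$ and of $\cJ_X$ and its derivatives at $\pm\iu$. By Cauchy's formula and Eq.~\eqref{moments},
\begin{equation}\label{bounded}
\|P\psi\|=O(1)\,,\qquad P\in\fA\,.
\end{equation}

We use the symbol $\simeq$ for equality, for all large $N$, up to a term $P/N$ (or $P\psi/N$) with $P\in\fA$. We shall show that
\begin{subequations}\label{rels}
\begin{align}
I_X(k)\psi&\simeq\sgn(k)\,\si_X(k)\psi\,,\label{rel1}\\
[I_X(k),\si_Y(l)]&\simeq I_{[X,Y]}(k+l)-2k\tr(XY)\,\de_{k+l,0}\,,\label{rel2}\\
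N^{-1}[\HA,\si_X(k)]&\simeq k\,I_X(k)\,.\label{rel3}
\end{align}
\end{subequations}
All three relations rely on the same observation. If $\cK$ is a Laurent polynomial and $\Theta\in\fsl\otimes\fsl$, adding and subtracting the diagonal terms gives
\begin{equation}\label{laurent}
\sum_{i\ne j}\cK(z_i,z_j)\Theta_{ij}=P-\frac{\tr(\Theta S_{12})}m\sum_i\cK(z_i,z_i)\,,\qquad P\in\fA\,.
\end{equation}

Since $\psi$ is a singlet, Eq.~\eqref{exch} remains true if $1/(x_i-x_j)$ is replaced by $1$. Hence Eqs.~\eqref{exch} and~\eqref{smeared} hold with $c_{ij}$ in place of $1/(x_i-x_j)$. For $v=z^k$ and $X=q^\al$, the left-hand side of~\eqref{smeared} is $2NI_X(k)\psi$. Furthermore $U_3=0$, $U_2\in\fA$ by Eq.~\eqref{laurent}, and $U_1=2(N\sgn k-2k)\si_X(k)$, because
\[
\sum_{i;\,i\ne j}z_i^kc_{ij}=(N\sgn k-2k)z_j^k\,,\qquad|k|<N\,.
\]
This proves~\eqref{rel1} for $X=q^\al$, and by $\mathrm{su}(m)$ covariance for all $X$.

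For the second relation we write $z_i^lY_i+z_j^lY_j=z_i^l(Y_i+Y_j)+(z_j^l-z_i^l)Y_j$. The first term yields $I_{[X,Y]}(k+l)$. The second one yields $1/(2N)$ times a sum~\eqref{laurent}, with
\[
\cK=z_i^kc_{ij}(z_j^l-z_i^l)\,,\qquad\Theta=[(X_1-X_2)S_{12},Y_2]\,.
\]
Both partial traces of $(X_1-X_2)S_{12}$ vanish, so that this operator and $\Theta$ lie in $\fsl\otimes\fsl$. Since $\cK(z,z)=-2lz^{k+l}$ and $\tr(\Theta S_{12})=2m\tr(XY)$, we obtain~\eqref{rel2}. Finally,
\[
[\HA,\si_X(k)]=\sum_{i\ne j}\frac{z_iz_j(z_i^k-z_j^k)}{(z_i-z_j)^2}\,(X_i-X_j)S_{ij}\,.
\]
The kernel differs from $\frac k2z_i^kc_{ij}$ by a Laurent polynomial, and~\eqref{rel3} follows from Eq.~\eqref{laurent}.

Relations~\eqref{rels} hold exactly in the WZW model, with $I_X(k)=\bar J^X_{-k}-J^X_k$ and with $\psi$ and $\HA/N$ replaced by $\Omega$ and $L_0+\bar L_0$. We deduce that
\begin{equation}\label{static}
\langle\psi,P\psi\rangle=\langle\Omega,P\Omega\rangle+O(N^{-1})\,,\qquad P\in\fA\,,
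\end{equation}
by induction on the degree. Consider a monomial $P\si_X(k)$. If $k=0$ both expectation values vanish. Otherwise let $B=\si_X(k)+\sgn(k)I_X(k)$, so that $B\psi\simeq2\si_X(k)\psi$ and $B^\dagger\psi\simeq0$. By Eq.~\eqref{bounded},
\[
2\langle\psi,P\si_X(k)\psi\rangle=\langle\psi,[P,B]\psi\rangle+O(N^{-1})\,.
\]
We expand the commutator using~\eqref{rel2} and $[\si_X(k),\si_Y(l)]=\si_{[X,Y]}(k+l)$, move the single factor $I$ in each term to the right, and apply~\eqref{rel1}. This gives $[P,B]\psi\simeq\tilde P\psi$ with $\deg\tilde P\le\deg P$. The same steps give the same $\tilde P$ in the WZW model, which completes the induction.

Set $\hat\cH=(\HA-\cE_0)/N$. In the same way, for each $P\in\fA$ there is a $\tilde P\in\fA$ such that $\hat\cH P\psi\simeq\tilde P\psi$ and $(L_0+\bar L_0)P\Omega=\tilde P\Omega$. In particular, $P'\Omega$ is a finite sum of eigenvectors $P_n\Omega$ of $L_0+\bar L_0$, with $P_n\in\fA$ and eigenvalue $n$. Now, by Eq.~\eqref{static}, $P\Omega=0$ implies that $\|P\psi\|=O(N^{-1/2})$. Hence both $(P'-\sum_nP_n)\psi$ and $(\hat\cH-n)P_n\psi$ are $O(N^{-1/2})$, and
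\[
\e^{-\iu t\hat\cH}P'\psi=\sum_n\e^{-\iu tn}P_n\psi+O\big((1+|t|)N^{-1/2}\big)\,.
\]
Taking the scalar product with $P\psi$ and using~\eqref{static} we arrive at Eq.~\eqref{main1}.

\begin{remark}
The space $\fA\Omega$ is invariant under $\si_X(k)$ and $I_X(k)$, and hence under $J$ and $\bar J$ separately. Thus the vectors in Eq.~\eqref{main1} exhaust the finite-energy states of the vacuum sector.
\end{remark}

\section{The loop equation}\label{sec.loop}

The entropy of a block receives comparable contributions from all distances to its endpoints, so that the limit~\eqref{main1} is not enough to compute it. In this section we derive an estimate that is uniform over almost all length scales.

\subsection{Logarithmic coordinates}

We shall choose real nodes $x_i$ and a parameter $T$ such that the block consists of the sites with $x_i>0$, and
\begin{equation}\label{TS}
x_i\in\cX\equiv\{x:1\le|x|\le\e^T\}\,,\qquad\cS_0=\frac{m-1}6\,T+O(1)\,.
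\end{equation}
We assume that $T$ is large, and set
\[
\ell=200\log T\,,\qquad\cX_0=\{x:\e^\ell\le|x|\le\e^{T-\ell}\}\,.
\]
There will also be a density of sites $\vr(x)$, and a function $\Delta$ equal to $-\vr'/(2\vr)$ or to $0$, with the following properties.
\begin{enumerate}[a)]
\item The number of nodes in any interval differs from the integral of $\vr$ by $O(1)$.
\item If $x_j\in\cX_0$, then $\displaystyle\sum_{i;\,i\ne j}\frac1{x_i-x_j}=\PV\int\frac{\vr(x)\,\dd x}{x-x_j}+\Delta(x_j)$.
\item On $\cX_0$ we have $(x\pa_x)^k(x\vr)^{-1}=O(\e^{-\ell})$ and $(x\pa_x)^k\ka_{\al\be}^{-2}=O(1)$ for $k\le3$. Moreover, $\sum_{x_i\in\cX_0}|b_{\al\be}(x_i)|/\vr(x_i)=O(\e^{-\ell})$.
\item For $\vp_i=q_i^\al\psi$, and also for $\vp_i=\ka_iE_i^{\be\al}\psi$,
\[
\sum_\pm\int_0^{T+1}\Big\|\sum_{0<\pm x_i\le\e^u}\vp_i\Big\|^2\,\dd u\le CT^3\,.
\]
\end{enumerate}

In the $A_{N-1}$ case let $\te_i=\pi(i-\frac12)/N$, $\te_*=\pi L/N$, and
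\[
x=(2L+1)\hat x\,,\qquad\hat x(\te)=\frac{\sin\te}{\sin(\te_*-\te)}\,,\qquad T=2\log(2L+1)\,.
\]
The nodes $x_i=x(\te_i)$ are M\"obius images of the $z_i$. They lie in $\cX$, since the moduli of the two sines are at least $\sin\frac\pi{2N}$ and differ by at most $\sin\te_*\le2L\sin\frac\pi{2N}$. We take
\[
\vr\,\dd x=\frac N\pi\,\dd\te=\frac N\pi\,\frac{\sin\te_*\,\dd\hat x}{1+2\hat x\cos\te_*+\hat x^2}\,.
\]
Properties a) and c) are then immediate, because $N\sin\te_*\ge2L$. Property b), with $\Delta=-\vr'/(2\vr)$, follows from the identity
\[
\frac{x'(\te_j)}{x(\te)-x(\te_j)}=\cot(\te-\te_j)-\frac{x''(\te_j)}{2x'(\te_j)}\,,
\]
since the cotangent contributes neither to the sum nor to the integral. Finally, $\vr\,\dd x\le L(1-|\hat x|)^{-2}\dd\hat x$. Hence either the set $\{0<\pm x_i\le\e^u\}$ or its complement has at most $1+L+L/|u-T/2|$ elements, and d) follows from Eq.~\eqref{sharp}.

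In the $D_N$ case we take
\[
x=\frac{2\xi-\xi_L-\xi_{L+1}}{\xi_L-\xi_{L+1}}\,,\qquad\e^T=\frac4{\xi_L-\xi_{L+1}}\,,\qquad\vr\,\dd x=\frac N\pi\,\frac{\dd\xi}{\sqrt{1-\xi^2}}\quad(|\xi|<1)\,.
\]
Equation~\eqref{gaps} gives $T=\log N+O(1)$ and property a). Property b), with $\Delta=0$, follows from Eq.~\eqref{equil}, since the Hilbert transform of the arcsine density vanishes on $(-1,1)$. The set $\cX_0$ contains $O(N\e^{-\ell})$ sites and stays away from $\xi=\pm1$. On this set $\vr$ is of order one and $b_{\al\be}=O(1/N)$, which yields c). Property d) follows from Eq.~\eqref{sharp} and summation by parts, as $\ka_{\al\be}$ has bounded variation.\medskip

We next introduce some notation. Writing $x=\pm\e^u$, we regard a function on $\cX$ as a pair of functions of $u\in[0,T]$. We denote by $\|f\|_k$ the supremum of its $u$-derivatives of order at most $k$. For a kernel $\cK(x,y)$, the norm $\|\cK\|_{1,1}$ is defined in the same way, with at most one derivative in each variable. We have
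\begin{equation}\label{divdiff}
\|f^\sharp\|_{1,1}\le C\|f\|_3\,,\qquad f^\sharp(x,y)\equiv x\,\frac{f(x)-f(y)}{x-y}\,.
\end{equation}
Indeed, $x/(x-y)=(1\mp\e^{u'-u})^{-1}$ is bounded together with its derivatives, once the pole $1/(u-u')$ is subtracted when $xy>0$.

Given numbers $a_1,\dots,a_N$, let
\[
[a]=\sum_\pm\int_0^{T+1}\Big|\sum_{0<\pm x_i\le\e^u}a_i\Big|\,\dd u\,.
\]
Summation by parts on each half-line gives
\begin{equation}\label{abel}
\Big|\sum_if(x_i)a_i\Big|\le\|f\|_1[a]\,,\qquad\Big|\sum_{i,j}\cK(x_i,x_j)a_ia_j\Big|\le\|\cK\|_{1,1}[a]^2\,.
\end{equation}
For the vectors $\vp_i$ in d), the Cauchy--Schwarz inequality yields
\begin{equation}\label{T4}
\sum_\bs[\vp(\bs)]^2\le CT^4\,.
\end{equation}
We take $\psi$ real, and write $\EE$ for the expectation with respect to $\psi(\bs)^2$. In particular, $\EE[q^\al]^2\le CT^4$. Finally, by a), if $f$ is smooth on $\RR$ and vanishes at infinity, then
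\[
\cR f\equiv\sum_if(x_i)-\int f\vr\,\dd x
\]
is bounded by $C$ times the total variation of $f$.

\subsection{Integration by parts}

Let $D(x):\ft\to\RR^n$ be linear maps depending smoothly on $x\in\cX$, and let $Z=\sum_iD(x_i)\bq_i$. Let $F:\RR^n\to\RR$ be smooth. Suppose that $\|D\|_3$, $|F|$, and all derivatives of $F$ of order at most three along unit vectors are bounded by $R\ge1$. We shall prove that, for every smooth function $\chi:\RR\to\ft$ supported in $\cX_0$,
\begin{multline}\label{loop}
\EE\Big(\nabla F(Z)\cdot\int D\chi'\,\dd x\Big)
=2\,\EE\Big(F(Z)\sum_j\bq_j\cdot\PV\int\frac{\chi(x)\,\dd x}{x-x_j}\Big)\\
+O\big(R^4T^4\e^{-\ell}\|\chi\|_3\big)\,.
\end{multline}
It is essential for what follows that the error does not depend on the dimension $n$.

By linearity we can assume that $\chi=\chi_0\bev_\al$. We set
\[
v=\chi_0/\vr\,,\qquad g=v/x\,,\qquad\de=\e^{-\ell}\|\chi\|_3\,,
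\]
so that $\|g\|_3\le C\de$ by c). We take the scalar product of Eq.~\eqref{smeared} with $F(Z)\psi$, and evaluate each side in turn.

Consider first the term of the left-hand side with a given $\be$. Let $\vp_i=\ka_iE_i^{\be\al}\psi$ and
\[
F_\bs(x)=F\big(Z(\bs)+D(x)(\bev_\al-\bev_\be)\big)\,,\qquad\|F_\bs\|_3\le CR^4\,.
\]
Then $\big(\ka_iE_i^{\be\al}F(Z)\psi\big)(\bs)=F_\bs(x_i)\vp_i(\bs)$. Interchanging $i$ and $j$ in the part containing $v_j$, this term becomes
\[
\sum_\bs\sum_{i\ne j}\frac{g(x_i)}{\ka_i^2}\,F_\bs^\sharp(x_i,x_j)\,\vp_i(\bs)\vp_j(\bs)\,.
\]
By Eqs.~\eqref{divdiff}--\eqref{T4}, the same sum with the diagonal $i=j$ included is $O(R^4T^4\de)$. The main contribution is therefore minus the diagonal, namely
\[
-\sum_{\bs,i}\frac{v_i}{\ka_i^2}\,F_\bs'(x_i)\vp_i(\bs)^2=-\EE\sum_iv_in_i^\al\,\nabla F(Z)\cdot D'(x_i)(\bev_\al-\bev_\be)\,.
\]
We now sum over $\be$, using $\sum_\be(\bev_\al-\bev_\be)=m\bev_\al$ and $mn_i^\al=1+mq_i^\al$. The result is
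\[
-\EE\sum_if(x_i)(1+mq_i^\al)\,,\qquad f=v\,\nabla F(Z)\cdot D'\bev_\al\,,\qquad\|f\|_1\le CR^2\de\,.
\]
The term with $q_i^\al$ is $O(R^2T^2\de)$, and $\cR f=O(R^2T\de)$. What remains is $-\EE\int f\vr\,\dd x$, which after an integration by parts is the left-hand side of~\eqref{loop}.

We turn to the right-hand side of Eq.~\eqref{smeared}. By c), $U_3=O(\de)$. The kernel
\[
\cK(x,y)=\frac{v(x)-v(y)}{x-y}=g^\sharp(x,y)+g(y)
\]
satisfies $\|\cK\|_{1,1}\le C\de$, and the diagonal missing in $U_2$ is $\frac{m-2}2\sum_iv'(x_i)q_i^\al$. Hence $\EE|U_2|\le CT^4\de$ by Eq.~\eqref{abel}. Finally, b) gives
\[
\sum_{i;\,i\ne j}\frac{v_i}{x_i-x_j}=\PV\int\frac{\chi_0(x)\,\dd x}{x-x_j}+f_1(x_j)\,,\qquad
f_1(y)=\cR\,\cK(\cdot,y)-v'(y)+v(y)\Delta(y)\,.
\]
For $x\notin\cX$ we have $\cK(x,y)=g(y)/(1-x/y)$. Thus $\cK(\cdot,y)$ and $y\pa_y\cK(\cdot,y)$ have total variation $O(T\de)$ on $\RR$. By c), the other two terms of $f_1$ have norm $O(\de)$, so that $\|f_1\|_1\le CT\de$. Therefore $\EE\big|\sum_jf_1(x_j)q_j^\al\big|\le CT^3\de$, and $U_1$ yields the right-hand side of~\eqref{loop}. This completes the proof.

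\section{Entanglement entropy of the spin chains}\label{sec.ent}

We shall compare $\psi$ with a Gaussian state through the function $\tau$. For any vector $\Psi$ in a tensor product of two Hilbert spaces, $\tau_\Psi(t)$ is the squared distance from $\Psi$ to the vectors of Schmidt rank at most $\e^t$. Hence it is invariant under local isometries, and
\begin{equation}\label{lip}
\big|\tau_\Psi(t)^{1/2}-\tau_{\Psi'}(t)^{1/2}\big|\le\|\Psi-\Psi'\|\,.
\end{equation}
For a unit vector, let $\cL=\int_0^\infty\tau\,\dd t=\sum_j\la_j\log j$. Then (cf.~Ref.~\cite{AO94})
\begin{equation}\label{AO}
\cL\le\cS\le\cL+1+\log(1+\cL)\,.
\end{equation}
The first inequality holds because $\la_j\le1/j$. The second one is Gibbs's inequality for the weights $j^{-1-1/\cL}$, whose sum is at most $1+\cL$.

\subsection{Factorization of the ground state}

We write $\bs=(\bs_+,\bs_-)$ according to the sign of $x_i$, and introduce the height functions
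\[
h_\pm(u)=\pm\sum_{0<\pm x_i\le\e^u}\bq_i\,.
\]
They vanish for $u<0$, and take constant values $Q_\pm$ for $u\ge T$. On the support of $\psi$ we have $Q_+=Q_-\equiv Q$. By d),
\begin{equation}\label{hbound}
\EE\big(\|h_+\|^2+\|h_-\|^2+|Q|^2\big)\le CT^3\,,
\end{equation}
where norms and scalar products of height functions are always taken in $L^2[0,T]$.

We shall need the convolution operators
\[
\sK f(u)=\int\frac{f(u')\,\dd u'}{4\cosh^2\frac{u-u'}2}\,,\qquad
\sM f(u)=f(u)+\PV\int\frac{f(u)-f(u')}{4\sinh^2\frac{u-u'}2}\,\dd u'\,.
\]
They multiply $\e^{\iu\om u}$ by $\pi\om/\sinh\pi\om$ and $\pi\om\coth\pi\om$, respectively. We claim that
\begin{equation}\label{fact}
\psi(\bs)=\de_{Q_+Q_-}\,f_+(\bs_+)f_-(\bs_-)\,\e^{\langle h_+,\sK h_-\rangle}
\end{equation}
for suitable real functions $f_\pm$. Indeed, the signs in Eq.~\eqref{jastrow} that involve both parts of the chain depend only on $Q$. Up to a constant, the logarithm of the modulus of the factors involving both parts is
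\[
\sum_{x_i>0>x_j}\bq_i\cdot\bq_j\,G(u_i,u_j)\,,\qquad G(u,u')=\log(\e^u+\e^{u'})\,,\quad u_i=\log|x_i|\,.
\]
Now
\[
G(u_i,u_j)=G(u_i,T)+G(T,u_j)-G(T,T)+\int_{u_i}^T\!\int_{u_j}^T\pa_u\pa_{u'}G\,\dd u'\,\dd u\,,
\]
and $-\pa_u\pa_{u'}G$ is the kernel of $\sK$. The last term thus gives $\langle h_+,\sK h_-\rangle$. Each of the others gives a function of $\bs_+$ or of $\bs_-$ alone, because $Q_+=Q_-$.

A first consequence of Eq.~\eqref{fact} is the rough bound
\begin{equation}\label{tail}
\int_{T^2}^\infty\tau_\psi(t)\,\dd t=O(1)\,.
\end{equation}
To see this, let $R\ge T$, and discard the configurations in which $\|h_+\|$, $\|h_-\|$ or $|Q|$ exceeds $R$. Their weight is at most $CT^3R^{-2}$. For the remaining ones, $\sK h_-$ (with $h_-$ restricted to $[0,T]$) is analytic and bounded by $CR$ in the strip $|\im u|\le2$. We truncate its Taylor series about each integer point at order $C\log R$, and round the coefficients. In this way $\sK h_-$ is approximated in $L^2[0,T]$, with error $R^{-2}$, by one of $\exp(CT\log^2R)$ fixed functions.

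This replacement changes the exponent in~\eqref{fact} by at most $1/R$. It turns $\psi$ into a sum of product vectors, one for each value of $Q$ and each approximating function. Hence $\tau_\psi(CT\log^2R)\le CT^3R^{-2}$ for all $R\ge T$, which implies~\eqref{tail}.

\subsection{Gaussian approximation of the height functions}

Let $T'=T+\ell$. Let $\cU\subset L^2([0,T'];\ft)$ be the real space of trigonometric polynomials with frequencies
\begin{equation}\label{freq}
\om=\frac{(2j-1)\pi}{T'}\le\ell\,,\qquad j=1,2,\dots\,,
\end{equation}
and let $\Pi$ be the orthogonal projector onto $\cU$. Note that $\dim\cU\le CT\ell$. We regard the elements of $\cU$ as antiperiodic functions on $\RR$, so that $\sK$ and $\sM$ act diagonally on $\cU$. We set
\[
Y=(Y_+,Y_-)\,,\qquad Y_\pm=\Pi\big(h_\pm1_{[0,T]}\big)\,,\qquad\MM=\begin{pmatrix}\sM&-\sK\\-\sK&\sM\end{pmatrix}.
\]
The eigenvalues of $\MM$ on $\cU^2$ are $\pi\om\tanh(\pi\om/2)$ and $\pi\om\coth(\pi\om/2)$, so that
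\begin{equation}\label{Mbounds}
(CT^2)^{-1}\le\MM\le C\ell\,.
\end{equation}
On $[0,T]^2$ the kernel of $\sK$ differs from its antiperiodization by $O(\e^{-\ell})$, and its symbol is $O(\e^{-\ell})$ for $\om>\ell$. Therefore
\begin{equation}\label{trunc}
\big|\langle h_+,\sK h_-\rangle-\langle Y_+,\sK Y_-\rangle\big|\le CT\e^{-\ell}\|h_+\|\,\|h_-\|\,.
\end{equation}

The loop equation gives no information near $u=0$ and $u=T$. We thus consider the subspace $\cV\subset\cU$ of functions vanishing at $u=0$ (and hence at $u=T'$) to order $r=\lceil30\ell^2\rceil$. Its codimension is at most $(m-1)r$. We decompose $y\in\cU^2$ as $y=w+z$, with $w\in\cV^2$ and $z\perp\cV^2$. Let $\ga_z(w)$ be the probability density on $\cV^2$ proportional to $\e^{-\langle y,\MM y\rangle}$. All these Gaussians are translates of $\ga_0$.

Let $\eta'=T^{-13}$, let $\mathbf g$ be an independent standard Gaussian vector in $\cU^2$, and let $p(q,y)$ be the joint density of $(Q,Y+\eta'\mathbf g)$. We write $\bar p(q,z)$ for its integral over $w$. The aim of this subsection is to show that
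\begin{equation}\label{TV}
\sum_q\int\big|p(q,y)-\bar p(q,z)\ga_z(w)\big|\,\dd y=O(T^{-4})\,.
\end{equation}

Let $\chi=(\chi_+,\chi_-)\in\cV^2$ be a unit vector. Then $|\chi^{(k)}|\le C\ell^{k+1/2}$ for all $k$. By Taylor's formula, at a distance at most $3\ell$ from $0$ or $T'$ we have
\[
|\chi^{(k)}|\le C\ell^{k+1/2}\,\frac{(3\ell^2)^{r-k}}{(r-k)!}\le\e^{-\ell^2}\,,\qquad k\le2\,.
\]
Let $\tilde\chi_\pm$ be the product of $\chi_\pm$ with a smooth cutoff equal to $1$ on $[\ell+1,T-\ell-1]$ and supported in $[\ell,T-\ell]$. Then $\chi-\tilde\chi$ and its first two derivatives are $O(\e^{-\ell^2})$ on $[-3\ell,T+4\ell]$. The function $\tilde\chi(\pm\e^u)=\tilde\chi_\pm(u)$ is supported in $\cX_0$, and $\|\tilde\chi\|_3\le C\ell^4$. We shall use it in Eq.~\eqref{loop}.

The derivative with respect to $x'$ of $\PV\int\tilde\chi(x)(x-x')^{-1}\dd x$ is $\PV\int(\tilde\chi(x)-\tilde\chi(x'))(x-x')^{-2}\dd x$. Integrating by parts and passing to logarithmic variables, we obtain
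\begin{align*}
\sum_j\bq_j\cdot\PV\int\frac{\tilde\chi(x)\,\dd x}{x-x_j}&=\sum_\pm\int_0^\infty h_\pm\cdot(\sM\tilde\chi_\pm-\sK\tilde\chi_\mp)\,\dd u\\
&=\langle\MM\chi,Y\rangle+O\big(T\e^{-\ell}(\|h_+\|+\|h_-\|+|Q|)\big)\,.
\end{align*}
In the last step the exponential decay of the kernels was used to discard the region $u>T$, and to replace $\tilde\chi$ by $\chi$ for $u\in[0,T]$.

The vector $Z=(Q_+,Y_+,Y_-)$ has the form required in Eq.~\eqref{loop}, with
\[
D(\e^u)\bev=\big(\bev,\Pi(1_{[u,T]}\bev),0\big)\,,\qquad D(-\e^u)\bev=\big(0,0,-\Pi(1_{[u,T]}\bev)\big)\,.
\]
We have $\|D\|_3\le T$, and $\int D\tilde\chi'\,\dd x=(0,\Pi\tilde\chi_+,\Pi\tilde\chi_-)=(0,\chi)+O(\e^{-\ell})$.

Given a measurable function $f(q,y)$ with $|f|\le1$, let $F(q,y)$ be the average of $f(q,y+\eta'\mathbf g)$ over $\mathbf g$. We extend $F$ from the lattice of values of $Q_+$ to all $q\in\ft$ by means of a fixed bump function of small support. The derivatives of $F$ up to order three along unit vectors are bounded by $R=C\eta'^{-3}=CT^{39}$. Since $\e^{-\ell}=T^{-200}$, Eq.~\eqref{loop} yields
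\[
\EE\,\pa_\chi F(Q,Y)=2\,\EE\big(F(Q,Y)\langle\MM\chi,Y\rangle\big)+O(T^{-39})\,.
\]
The left-hand side equals $-\sum_q\int f\,\pa_\chi p\,\dd y$. The expectation on the right equals $\sum_q\int f\langle\MM\chi,y\rangle p\,\dd y+O(\eta'\ell)$. As $f$ is arbitrary,
\begin{equation}\label{score}
\sum_q\int\big|\pa_\chi p+2\langle\MM\chi,y\rangle p\big|\,\dd y\le C\eta'\ell\,.
\end{equation}

We now use the Maurey--Pisier inequality~\cite[Chapter~2]{Pi86}. It states that a Gaussian density $\ga$ with covariance at most $\si^2$, in any dimension, satisfies
\[
\int\Big|f-\int f\ga\Big|\,\ga\le\sqrt{\pi/2}\;\si\int|\nabla f|\,\ga\,.
\]
We apply it for each $(q,z)$ to $f=p/\ga_z$, with $\si=CT$ by Eq.~\eqref{Mbounds}. The integrand in~\eqref{score} is precisely $|\pa_\chi f|\,\ga_z$. Summing over an orthonormal basis of $\cV^2$, we bound the left-hand side of~\eqref{TV} by $CT\cdot T\ell\cdot\eta'\ell$. This proves Eq.~\eqref{TV}.

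\subsection{Comparison of the Schmidt spectra}

Let $\Gamma(w_+,w_-)=\ga_0(w)^{1/2}$, regarded as a unit vector in $L^2(\cV)\otimes L^2(\cV)$. We shall next prove that, for all $t$,
\begin{equation}\label{compare}
\tau_\Gamma(t)-CT^{-2}\le\tau_\psi(t)\le\tau_\Gamma(t-C\ell^3)+CT^{-2}\,.
\end{equation}

We choose orthonormal coordinates in $\cU$ adapted to $\cV$, and divide $\cU^2$ into cubes of side $\eta=T^{-7}$. The center of the cube containing $y$ will be denoted by $\hat y=\hat w+\hat z$. On average over the translations of the grid, the probability that $Y$ and $Y+\eta'\mathbf g$ lie in different cubes is at most $CT\ell\,\eta'/\eta=O(T^{-4})$. We fix a grid for which this bound holds, and denote by $\mu(q,\hat y)$ the law of $(Q,\hat Y)$.

Let $\psi'$ be the vector obtained from~\eqref{fact} by replacing the exponent with $\langle\hat Y_+,\sK\hat Y_-\rangle$, and setting $f_\pm=0$ whenever $\|h_\pm\|>T^4$. The discarded weight is $O(T^{-5})$, by Eq.~\eqref{hbound}. On the remaining configurations the exponent changes by $O(T^{-2})$, by Eq.~\eqref{trunc} and the bound $|Y-\hat Y|\le T\eta$. Hence $\|\psi-\psi'\|=O(T^{-2})$.

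Regard now $\psi$ and $\psi'$ as matrices with indices $\bs_+$ and $\bs_-$, and divide them into blocks according to the values of $(Q_+,\hat Y_+)$ and $(Q_-,\hat Y_-)$. Each block of $\psi'$ is a nonnegative multiple of the product of the corresponding restrictions of $f_+$ and $f_-$. Thus $\psi'$ has the same singular values as the matrix of the norms of its blocks. The latter matrix is at a distance at most $\|\psi-\psi'\|$ from the analogous matrix for $\psi$, which is $\de_{qq'}\,\mu(q,\hat y)^{1/2}$. Finally, this matrix is locally isometric to the function
\[
\Psi_1(q,\hat z_+,w_+;q',\hat z_-,w_-)=\de_{qq'}\big(\eta^{-2\dim\cV}\mu(q,\hat w+\hat z)\big)^{1/2}\,,
\]
in which $w_\pm\in\cV$ are continuous variables. By Eq.~\eqref{lip}, $\tau_\psi=\tau_{\Psi_1}+O(T^{-2})$.

Let $\bar\mu(q,\hat z)$ be the marginal of $\mu$, and set
\[
\Psi_2=\de_{qq'}\big(\bar\mu(q,\hat z)\,\ga_{\hat z}(w)\big)^{1/2}\,.
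\]
By Eq.~\eqref{TV} and the choice of the grid, $\mu$ is within $O(T^{-4})$ in total variation of the masses given to the cubes by $\bar p\,\ga_z$. By Eq.~\eqref{Mbounds}, the derivative of $\ga_z$ along a unit vector of $\cV^2$ has $L^1$ norm at most $C\sqrt\ell$, and the center of $\ga_z$ is a linear function of $z$ of norm at most $CT^2\ell$. Since $|z-\hat z|\le C\ell\eta$, replacing $\ga_z$ by $\ga_{\hat z}$ costs $CT^2\ell^{5/2}\eta$ in $L^1$. Replacing the averages of $\ga_{\hat z}$ over the cubes by $\ga_{\hat z}$ itself costs $CT\ell^{3/2}\eta$. Hence
\[
\|\Psi_1-\Psi_2\|^2\le\|\Psi_1^2-\Psi_2^2\|_{L^1}=O(T^{-4})\,,
\]
and therefore $\tau_\psi=\tau_{\Psi_2}+O(T^{-2})$.

The block of $\Psi_2$ with given $(q,\hat z_+,\hat z_-)$ is $\bar\mu^{1/2}$ times a translate of $\Gamma$, and translations are local unitary maps. Every block of a matrix of rank at most $\e^t$ has rank at most $\e^t$, so that $\tau_{\Psi_2}\ge\tau_\Gamma$. Conversely, by Eq.~\eqref{hbound} all but $O(T^{-5})$ of the weight lies in blocks with $|q|,|\hat z_\pm|\le2T^4$. Since $z$ has $O(\ell^2)$ components, there are at most $\e^{C\ell^3}$ such blocks. Truncating each of them separately gives $\tau_{\Psi_2}(t)\le\tau_\Gamma(t-C\ell^3)+O(T^{-5})$. This completes the proof of Eq.~\eqref{compare}.

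\subsection{Entropy of the Gaussian state}

It only remains to analyze the state
\[
\Gamma\propto\exp\Big(-\tfrac12\langle w_+,\sM w_+\rangle-\tfrac12\langle w_-,\sM w_-\rangle+\langle w_+,\sK w_-\rangle\Big)\,.
\]
The quadratic forms $0<\sK<\sM$ can be diagonalized simultaneously on $\cV$. This local change of variables turns $\Gamma$ into a product of factors
\[
\exp\Big(-\frac{x^2+y^2}2+\frac{xy}{\cosh(\ve_j/2)}\Big)\,,\qquad0<\ve_1\le\ve_2\le\cdots\,.
\]
By Mehler's formula, such a factor has Schmidt weights $(1-\e^{-\ve_j})\e^{-k\ve_j}$, $k=0,1,\dots$

On the whole space $\cU$ the quotient of the two symbols is $1/\cosh\pi\om$. The corresponding numbers $\ve_j^0$ are thus the values $2\pi\om$, with $\om$ as in~\eqref{freq}, each repeated $2(m-1)$ times. Their density is $(m-1)T'/(2\pi^2)$. If $r'=O(\ell^2)$ is the codimension of $\cV$, the min-max principle gives $\ve_j^0\le\ve_j\le\ve^0_{j+r'}$. Hence, for every positive decreasing function $f$,
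\begin{equation}\label{interlace}
0\le\sum_jf(\ve_j^0)-\sum_jf(\ve_j)\le r'f(2\pi^2/T')\,.
\end{equation}

Let $\mathsf j$ be a random index distributed according to the Schmidt weights $\la_j$ of $\Gamma$, and let $\Xi=-\log\la_{\mathsf j}$. Then $\Xi$ is a sum of independent variables, one for each $\ve_j$. Their means and variances are given by the decreasing functions
\[
\frac\ve{\e^\ve-1}-\log(1-\e^{-\ve})\,,\qquad\frac{\ve^2}{4\sinh^2(\ve/2)}\,,
\]
and their third absolute central moments are $O(\e^{-\ve/2})$. Both functions have integral $\pi^2/3$ over $(0,\infty)$, and are $O(\log T)$ at $\ve=2\pi^2/T'$. Comparing the sums over $\ve_j^0$ with integrals and using~\eqref{interlace}, we find that the mean $\cS_\Gamma$ of $\Xi$ and its variance are both equal to
\begin{equation}\label{meanvar}
\frac{m-1}6\,T+O(\ell^3)\,.
\end{equation}
The third moments add up to $O(T)$, so that $\Xi$ is asymptotically normal by Lyapunov's theorem.

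Now $\log\mathsf j\le\Xi$, and by Eq.~\eqref{AO} the difference has mean $O(\log T)$. Hence $\log\mathsf j$ obeys the same central limit theorem. Since $\tau_\Gamma(t)$ is the probability that $\log\mathsf j>t$, and $\ell^3=o(\sqrt T)$, Eqs.~\eqref{TS} and~\eqref{compare} yield statement III).

Finally, $\tau_\Gamma(t)\le CT^2/t^2$ by Chebyshev's inequality, so that Eq.~\eqref{tail} also holds for $\Gamma$. Integrating~\eqref{compare} over $[0,T^2]$ we obtain $\cL_\psi=\cL_\Gamma+O(\ell^3)$. By Eqs.~\eqref{AO} and~\eqref{meanvar},
\[
\cS=\cS_\Gamma+O(\ell^3)=\frac{m-1}6\,T+O(\log^3T)\,.
\]
In view of Eq.~\eqref{TS}, this is statement II).

\section{Concluding remarks}\label{sec.remarks}

We have shown that the spin density of the $\mathrm{su}(m)$ Haldane--Shastry chain generates in the limit two commuting level-one current algebras, evolving with the conformal Hamiltonian. We have also shown that its ground state entropy grows as predicted for central charge $m-1$. The ground states of the $D_N$ chain obey the corresponding boundary law, although they are invariant neither under translations nor under $\mathrm{su}(m)$. The factor two between both laws has a simple origin in the proof: each cut provides $\log L$ units of logarithmic scale, and each unit carries an entropy $(m-1)/6$. By Eq.~\eqref{main3}, the Schmidt rank needed to reproduce the ground state with a fixed error is $\exp\big(\cS_0+(y+o(1))\sqrt{\cS_0}\,\big)$, where $y$ is a Gaussian quantile. This agrees with the entanglement spectrum predicted in Ref.~\cite{CL08}.

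Several finer predictions are not covered by our results. The error in Eq.~\eqref{main2} comes from the $O(\ell^2)$ modes near the ends of the range of scales, whose distribution we have not determined. It is too large to detect the constant term, and hence to distinguish $L$ from the chord length $\frac N\pi\sin\frac{\pi L}N$ or to find the boundary entropy of the $D_N$ chain. The R\'enyi entropies of order different from one depend on atypical Schmidt vectors, and would require a large deviation version of Eq.~\eqref{TV}. Likewise, statement I) concerns the currents, and not the primary fields describing the oscillating part of the spin density.

Finally, the proof of the bound~\eqref{moments} does not use the position of the sites, and the rest of the entropy computation depends on them only through Eq.~\eqref{TS} and properties a)--d). It is therefore natural to try the same method on the chains of $BC_N$ and $B_N$ type, on the $D_N$ chain with odd $m$, and on the rational chains, whose sites are also zeros of classical orthogonal polynomials.

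\end{document}
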